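\documentclass{article}
\usepackage{amsmath,amssymb}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\OO{{\mathcal O}}
\def\<{\langle}
\def\>{\rangle}
\def\e{\varepsilon}
\def\la{\lambda}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
\def\n{\noindent}
\newcommand{\Sec}[1]{\bigskip\n{\sc #1}\par\nopagebreak}
\newcommand{\Sub}[1]{\medskip\n{\bf #1}\par\nopagebreak\smallskip}
\newcommand{\St}[2]{\par\smallskip\n{\sc #1.} {\it #2}\par\smallskip}
\newcommand{\Pf}{\n{\it Proof.} }

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Trace forms of \'etale algebras of arbitrary rank}

\bigskip

Our aim is to describe, for every $n$ and every field $K$, the quadratic forms of rank $n$ which can be written $x\mapsto \Tr_{L/K}(x^2)$ with $L$ an \'etale $K$-algebra. Serre did this for $n\leqslant 7$ ([Se 03], chap.~IX). For larger $n$, his determination of the invariants of $S_n$ and $A_n$ ([Se 03], [Se 24]) gives necessary conditions, and much is known over number fields ([CP 84], [EK 94]). Over a general field the problem has remained largely open, cf.~[RS 19].

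\smallskip

Notation is fixed in \S1, and the results are stated in \S2. Every trace form of rank $n$ comes from an algebra whose Galois group lies in a Weyl group $H_n\subset S_n$ of type $B_{2[n/4]}$ or $B_{2[n/4]}\times B_1$ (th.~2.1.1). Over an infinite field, the trace forms are thus exactly those of the even and of the odd polynomials. They depend on $[\frac n2]$ parameters, and on $2[\frac n4]$ parameters in the case of $A_n$; these are the top degrees of Serre's invariants.

The proof is in \S3. It uses the Calogero--Moser matrix $(1/(x_i-x_j))$ and its commutation relation ([KKS 78], [Wi 98]). Mestre [Me 90] used this matrix to deform algebras of odd rank without changing their trace form. Scavia, Tschinkel and Zhang [STZ 26] have just used a variant of it to solve Noether's problem for $A_n$. Our computation in \S3.2 is of the same kind as theirs, although they do not consider trace forms.

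\smallskip

The description cannot be simplified: $H_n$ is, up to conjugation, the smallest subgroup of $S_n$ which gives all trace forms over all fields (cor.~2.2.2). In particular a $2$-group suffices if and only if $n\leqslant 7$, and a solvable group if and only if $n\leqslant 11$. Since the $2$-Sylow subgroup always suffices after an extension of odd degree, cohomological and Witt invariants cannot prove this. We use instead the monodromy of an algebra along the space of monomial valuations (\S\S4, 5). A weaker bound, valid also over $\C$, is proved in \S6.

\smallskip

In \S7 we construct, in every rank $\geqslant 18$, a form which is not a trace form but becomes one over a cubic extension. Hence no criterion made of invariants and prescribed subforms can characterize trace forms in general.

\smallskip
\n{\it Convention.} Fields have characteristic $\neq 2$, and quadratic forms are nondegenerate.

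\Sec{\S1. Notation and standard facts}

\Sub{1.1. Trace forms.}

Let $L$ be an \'etale algebra of rank $n$ over a field $K$, and let $K_s$ be a separable closure of $K$. The group ${\rm Gal}(K_s/K)$ permutes the $n$ homomorphisms $L\to K_s$. Its image in $S_n$, defined up to conjugation, is the {\it Galois group} of $L$. Extending the scalars replaces it by a subgroup.

For $a\in L^\times$ we put $q_{L,a}(x)=\Tr_{L/K}(ax^2)$, and $q_L=q_{L,1}$. A {\it trace form} is a form isomorphic to some $q_L$. The determinant of $q_L$ is the discriminant of $L$; it is a square if and only if the Galois group lies in $A_n$. We have $\det q_{L,a}=N_{L/K}(a)\det q_L$. Orthogonal sums are written additively. If $E$ is \'etale, $a\in E^\times$ and $E[\sqrt a]=E[X]/(X^2-a)$, then
$$q_{E[\sqrt a]}\simeq \<2\>(q_E+q_{E,a}).\leqno(1.1.1)$$

\Sub{1.2. The groups $H_n$.}

Let $B_m=\{\pm1\}^m\rtimes S_m$ be the centralizer in $S_{2m}$ of an involution without fixed points. An algebra of rank $2m$ has its Galois group in a conjugate of $B_m$ if and only if it is of the form $E[\sqrt a]$. Throughout we write
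$$n=4h+c=2m+\e,\qquad 0\leqslant c\leqslant 3,\quad 0\leqslant\e\leqslant1,$$
and we define a subgroup $H_n$ of $B_m\subset S_n$ by
$$H_n=B_{2h}\ \hbox{ if } c=0,1;\qquad H_n=B_{2h}\times B_1\ \hbox{ if } c=2,3.$$
It is a $2$-group if and only if $n\leqslant7$. It is solvable if and only if $n\leqslant 11$.

\Sub{1.3. Henselian fields.}

Let $F$ be a henselian valued field, with finitely generated value group $\Delta$ and residue field of characteristic $0$. We lift the residue field to a subfield $\kappa$ of $F$. Put $V=\Delta/2\Delta$, and choose a homomorphic section $\mu\mapsto t^\mu$ of $F^\times/F^{\times2}\to V$. Every form over $F$ can be written $\sum_{\mu\in V}\<t^\mu\>q_\mu$ with $q_\mu$ defined over $\kappa$. By {\it Springer's theorem} (cf.~[La 05], VI.1), the form determines the Witt classes of the $q_\mu$, and it is anisotropic if and only if they all are. In that case it determines them up to isomorphism.

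A finite extension $M/F$ is tame ([EP 05], chap.~5). Let $M_0$ be its largest unramified subfield, and $C$ the quotient of the value group of $M$ by $\Delta$. Then $M$ has an $M_0$-basis $(\theta_\gamma)_{\gamma\in C}$ with $\theta_0=1$ and $\theta_\gamma\theta_{\gamma'}\in M_0\theta_{\gamma+\gamma'}$. For $\gamma\ne0$ the trace vanishes on $M_0\theta_\gamma$. Hence:

\smallskip
\n(1.3.1) \ {\it $q_M$ is the sum of its restrictions to the $M_0\theta_\gamma$ with $2\gamma=0$, and of a hyperbolic form which is zero only if $2C=0$.}
\smallskip

We say that an \'etale $F$-algebra has {\it ramification of exponent $2$} if $2C=0$ for each of its field factors. This holds when its trace form is anisotropic. Each factor is then obtained from its $M_0$ by adjoining square roots. Grouping the factors and using (1.1.1), we get:

\St{Lemma 1.3.2}{Let $L$ have ramification of exponent $2$. For each subspace $U$ of $V$ there are an \'etale $\kappa$-algebra $E_U$ (possibly $0$) and a homomorphism $\beta_U:U\to E_U^\times/E_U^{\times2}$, unique up to isomorphism, such that
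$$L\simeq\prod_U\,(E_U\otimes_\kappa F)\big[\sqrt{\beta_U(\mu)t^\mu}\ ;\ \mu\hbox{ in a basis of }U\big].$$
We have $q_L\simeq\sum\<t^\mu\>q_\mu$, with $q_\mu=\sum_{U\ni\mu}\<|U|\>\,q_{E_U,\beta_U(\mu)}$.}

\n{\it Example.} For $F=\kappa((t))$ this gives $L\simeq (L_0\otimes F)\times (E\otimes F)[\sqrt{ta}]$, and
$$q_L\simeq \big(q_{L_0}+\<2\>q_E\big)+\<2t\>q_{E,a}.\leqno(1.3.3)$$

\Sec{\S2. Statement of the results}

\Sub{2.1. The description of trace forms.}

\St{Theorem 2.1.1}{Let $q$ be a quadratic form of rank $n=4h+c$ over a field $K$. The following are equivalent:

{\rm(a)} $q$ is a trace form.

{\rm(b)} $q$ is the trace form of an \'etale algebra whose Galois group lies in a conjugate of $H_n$.

{\rm(c)} There are an \'etale algebra $E$ of rank $2h$, and $a\in E^\times$, $b\in K^\times$, such that
$$q\simeq\<2\>(q_E+q_{E,a})+r,$$
where $r=0,\ \<1\>,\ \<2,2b\>,\ \<1,2,2b\>$ for $c=0,1,2,3$ respectively.}

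When $K$ is infinite, an invertible element of an \'etale algebra can be multiplied by a square so as to generate it. Since $H_n\subset B_m$, we obtain:

\St{Corollary 2.1.2}{Let $K$ be infinite. The trace forms of rank $n=2m+\e$ are those of the algebras $K[X]/(X^\e f(X^2))$, where $f$ is separable of degree $m$ and $f(0)\ne0$.}

\n[Explicitly, let $\pi_j$ be the sum of the $j$-th powers of the roots of $f$. The form is the sum of $\e\<1\>$ and of the two forms with matrices $(2\pi_{i+j})$ and $(2\pi_{i+j+1})$, $0\leqslant i,j<m$.]

\St{Corollary 2.1.3}{Let $k$ be a field. Every trace form of rank $n$ over an extension of $k$ comes from a trace form over a subextension of transcendence degree $\leqslant[\frac n2]$, and $\leqslant 2[\frac n4]$ if its determinant is $1$. Both bounds are best possible.}

\Pf We may assume that the field is infinite. In (c), write $E[\sqrt a]=K[X]/(f(X^2))$. The parameters are the $2h$ coefficients of the monic polynomial $f$, together with $b$ if $c\geqslant2$. If the determinant is $1$, we may take for $b$ the discriminant of $f(X^2)$.

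For the lower bounds we may assume $k$ algebraically closed. Take the product of $\e$ algebras of rank $1$ and of the $k(t_1,\dots,t_m)[\sqrt{t_i}]$, resp.\ of $c$ algebras of rank $1$ and of the $k(t_1,\dots,t_{2h})[\sqrt{t_{2i-1}},\sqrt{t_{2i}}]$. With $d=m$, resp.\ $d=2h$, the Stiefel--Whitney class $w_d$ of the trace form is $(t_1)\cdots(t_d)\ne0$. But $H^d(K,\Z/2\Z)=0$ if $K$ has transcendence degree $<d$ over $k$.

\Sub{2.2. The group $H_n$ is optimal.}

\St{Theorem 2.2.1}{Let $k$ be a formally real field, for instance $\Q$ or $\R$. There is a trace form $q$ of rank $n$, over a purely transcendental extension of $k$, such that the Galois group of every \'etale algebra with trace form $q$ contains a conjugate of $H_n$.}

Together with th.~2.1.1, this gives:

\St{Corollary 2.2.2}{Let $H$ be a subgroup of $S_n$. In order that every trace form of rank $n$, over every field, come from an algebra with Galois group in a conjugate of $H$, it is necessary and sufficient that $H$ contain a conjugate of $H_n$.}

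Over other ground fields we prove less:

\St{Theorem 2.2.3}{Let $k$ be any field of characteristic $0$. There is a trace form $q$ of rank $n=4h+c$, over a purely transcendental extension of $k$, such that $S_h$ is a subquotient of the Galois group of every \'etale algebra with trace form $q$. If $c\leqslant 1$, one can take $q$ of determinant $1$.}

Thus, over $\C$ as well, solvable algebras do not suffice once $n\geqslant20$.

\Sub{2.3. Extensions of odd degree.}

\St{Theorem 2.3.1}{For every $n\geqslant18$ there is a quadratic form of rank $n$, over a field $K=\Q(t_1,\dots,t_r)$, which is not a trace form, but which becomes one over $K(\sqrt[3]2)$.}

\n{\it Remarks.}

1. The vanishing of a Witt invariant or of a mod $2$ cohomological invariant is insensitive to extensions of odd degree. So is the presence of a given subform, and so is the property of being a Pfister form ([Ro 99]). By th.~2.3.1, conditions of this kind cannot replace (c) in th.~2.1.1.

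2. Two points are left open. We do not know whether th.~2.2.1 holds for $k=\C$, nor what the smallest $n$ in th.~2.3.1 is.

\Sec{\S3. Proof of theorem 2.1.1}

\smallskip
By \S1.2 and (1.1.1), (b) and (c) are equivalent, and they imply (a). Over a finite field, forms are classified by rank and determinant, so that a trace form of rank $n\geqslant2$ is that of some $K^{n-2}\times K[\sqrt d]$; this gives (b). {\it We now assume that $K$ is infinite.}

\Sub{3.1. The operators $X$, $Y$, $Z$.}

Let $L$ be \'etale of rank $n$. Put $(z,z')=\Tr_{L/K}(zz')$, and denote adjoints by~$*$. Let $x$ be a generator of $L$. Identify $L\otimes K_s$ with $K_s^n$, so that $x=(x_1,\dots,x_n)$ and $(\ ,\ )$ is the standard scalar product. The matrix
$$Y_{ij}=\frac1{x_i-x_j}\quad(i\ne j),\qquad Y_{ii}=0,$$
commutes with the semilinear Galois action, so it is a $K$-endomorphism of $L$. Let $X$ be multiplication by $x$, and put $Z=-YXY$. Then $X^*=X$, $Y^*=-Y$ and $Z^*=Z$. All the entries of $XY-YX+1$ are equal to $1$. Hence, for every endomorphism $A$ of $L$,
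$$(1,A1)=\tr A+\tr\big(A(XY-YX)\big).\leqno(3.1.1)$$

\St{Lemma 3.1.2}{Let $a\in L^\times$. There is a generator $x\in aL^{\times2}$ for which $Y$ and $Z$ have separable characteristic polynomials.}

\Pf These are Zariski-open conditions on $z$, where $x=az^2$. So it is enough to satisfy each of them with distinct nonzero $x_i$ in some extension of $K$. This is clear for $n\leqslant1$, and we pass from $n-2$ to $n$.

Choose suitable $x_3,\dots,x_n$ in an algebraically closed field, and take $x_1=\eta$, $x_2=-\eta$, where $\eta$ is an indeterminate. Let $A$ be $Y$ or $Z$, and let $A'$ be the corresponding matrix for $x_3,\dots,x_n$. Since $Z_{ij}=\sum_l Y_{il}Y_{jl}x_l$, we have in both cases
$$A=\eta^{-1}\begin{pmatrix}A_0&0\\0&0\end{pmatrix}+R,\qquad\hbox{with } A_0=\tfrac12\begin{pmatrix}0&1\\-1&0\end{pmatrix}\ \hbox{ or }\ \tfrac14\begin{pmatrix}-1&0\\0&1\end{pmatrix},$$
where $R$ is regular at $\eta=0$ and its lower right block specializes to $A'$. As $A_0$ has two distinct nonzero eigenvalues, $A$ has two distinct eigenvalues of $\eta$-adic valuation $-1$. Moreover $\eta^2\det(T-A)$ specializes to $\det A_0\cdot\det(T-A')$. By Hensel's lemma, $A$ also has $n-2$ distinct integral eigenvalues.

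\Sub{3.2. From $S_n$ to $B_m$.}

\St{Proposition 3.2.1}{Let $L$ be \'etale of rank $2m+\e$. There are an \'etale algebra $E$ of rank $m$ and $a\in E^\times$ such that $q_L\simeq\e\<1\>+\<2\>(q_E+q_{E,a})$.}

\Pf Choose $x$ as in lemma 3.1.2. Then $M=K[Y]$ is \'etale of rank $n$, and $\tr A=\Tr_{M/K}A$ for $A\in M$. Such an $A$ commutes with $Y$, so the last term of (3.1.1) vanishes. Applying this to $A^*A\in M$ gives
$$q_L(A1)=(1,A^*A1)=\Tr_{M/K}(A^*A).$$
The right side is a nondegenerate form on $M$. Therefore $A\mapsto A1$ is injective, and it is an isometry from this form onto $q_L$.

Since $Y^*=-Y$, the characteristic polynomial of $Y$ is $T^\e f(T^2)$, with $f$ separable and $f(0)\neq0$. Hence $M=K^\e\times E[\sqrt u]$, where $E=K[u]/(f)$. The involution $*$ fixes $K^\e\times E$ and changes the sign of $\sqrt u$. The form $\Tr_{M/K}(A^*A)$ is thus $\e\<1\>+\<2\>(q_E+q_{E,-u})$.

\Sub{3.3. From $B_{2h+1}$ to $B_{2h}\times B_1$.}

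\St{Proposition 3.3.1}{Let $E$ be \'etale of odd rank $m$, and let $a\in E^\times$. There are an \'etale algebra $E'$ of rank $m-1$, and $a'\in E'^\times$, $b\in K^\times$, such that
$$q_E\simeq q_{E'}+\<1\>\quad\hbox{and}\quad q_{E,a}\simeq q_{E',a'}+\<b\>.$$}

\Pf Apply \S3.1 to $E$. By lemma 3.1.2 we may assume that $a=x$ and that $M=K[Z]$ is \'etale of rank $m$. For $j\geqslant0$, cyclicity of the trace gives
$$\tr(Z^jXY)=(-1)^j\tr\big((XY^2)^jX\cdot Y\big).$$
This is $0$, because $(XY^2)^jX$ is self-adjoint and $Y$ is skew. Taking adjoints gives $\tr(Z^jYX)=0$. By (3.1.1), we thus have $(1,A1)=\Tr_{M/K}A$ for $A\in M$. As in \S3.2, it follows that $A\mapsto A1$ is an isometry from $q_M$ onto $q_E$.

Since $m$ is odd, $Y$ is singular, and so is $Z$. Hence $M=E'\times K$ and $Z=(a',0)$, with $a'$ invertible. This proves the first formula. For $A\in E'$ we have
$$q_{E,a}(YA1)=(YA1,XYA1)=(A1,ZA1)=q_{E',a'}(A).$$
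So $q_{E',a'}$ is a subform of $q_{E,a}$, of codimension $1$. This proves the second formula.

\smallskip
\n{\it End of the proof of th.~2.1.1.} If $m$ is even, prop.~3.2.1 gives (c). If $m$ is odd, apply prop.~3.3.1 to the pair $(E,a)$ of prop.~3.2.1.

\Sec{\S4. Monomial valuations}

\Sub{4.1. Notation.}

Let $k_1$ be a field of characteristic $0$, and let $\Omega=k_1(a_1,\dots,a_m)$ be a field of rational functions. A point $p\ne0$ of $\R^m$ defines a valuation $v_p$ of $\Omega$ by
$$v_p\Big(\sum c_\la a^\la\Big)=\min\{p\cdot\la\ ;\ c_\la\ne0\}.$$
Let $\Omega_p$ be the completion, and put $\Lambda_p=\{\la\in\Z^m\ ;\ p\cdot\la=0\}$. The value group is $\Delta_p=\Z^m/\Lambda_p$. The subfield $\kappa_p=k_1(a^\la\,;\ \la\in\Lambda_p)$ maps isomorphically onto the residue field. We write $W_r$ for the set of $p\neq 0$ such that $\Lambda_p$ has rank $\leqslant r$. By a {\it ball} we mean an open ball not containing $0$.

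\n[These valuations form the skeleton of a torus in the sense of Berkovich [Be 90]. We prove directly the little that we need.]

\Sub{4.2. Continuous families.}

Let $W\subset\R^m-\{0\}$. A family $(z_p)_{p\in W}$, with $z_p\in\Omega_p$, is called {\it continuous} if, for every $p_0\in W$ and every real $s$, there is $r\in\Omega$ such that $v_p(z_p-r)>s$ for all $p\in W$ close to $p_0$. These families form an $\Omega$-algebra $\OO(W)$. For $z\in\OO(W)$, the function $p\mapsto v_p(z_p)\in\R\cup\{\infty\}$ is continuous, since this is so for $z\in\Omega$. A homomorphism into $\OO(W)$ will also be called a continuous family of homomorphisms into the $\Omega_p$.

\St{Lemma 4.2.1}{Let $A$ be an \'etale $\Omega$-algebra.

{\rm(a)} Every homomorphism $A\to\Omega_{p_0}$ extends to a continuous family on a ball centered at $p_0$.

{\rm(b)} The set where two continuous families of homomorphisms agree is open and closed.}

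\Pf Write $A=\Omega[T]/(P)$, and let $z\in\Omega_{p_0}$ be a root of $P$. Choose $\theta\in\Omega^\times$ of large valuation, and then $r\in\Omega$ very close to $z$. We get
$$P(r+\theta T)/\theta P'(r)=b_0+T+b_2T^2+\cdots,$$
where the $b_j$ and $(z-r)/\theta$ have positive valuation at $p_0$. On a small ball, the $v_p(b_j)$ stay above a positive constant. The iteration $T\mapsto -b_0-b_2T^2-\cdots$, started at $0$, then converges uniformly on that ball. This gives (a).

For (b), write $P(T)-P(T')=(T-T')Q(T,T')$. If $z,z'$ are continuous families of roots of $P$, the sets $\{z\ne z'\}$ and $\{Q(z,z')\ne0\}$ are open and complementary.

\smallskip
The isomorphisms between two \'etale algebras are the points of a finite \'etale scheme. So an isomorphism over $\Omega_{p_0}$ extends to one over $\OO(D)$, for some ball $D$ centered at $p_0$. The same holds for pairs $(E,\ a \bmod\hbox{squares})$: consider the algebras $E[\sqrt a]$ with their involutions.

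\Sub{4.3. Gluing.}

Assume $m\geqslant3$. The complement of $W_r$, for $r=1,2$, is a countable union of linear subspaces of codimension $r+1$. Two points of $W_1$ are therefore joined inside $W_1$ by two segments through any sufficiently general third point. Hence:

\smallskip
\n(4.3.1) \ {\it If $D$ is open, convex and nonempty, $D\cap W_1$ is connected and dense in $D$.}
\smallskip

Let $S$ be a finite group acting on $\Omega$, preserving $k_1$ and permuting the $a_i$. Put $K=\Omega^S$. Each $\sigma\in S$ induces isometries $\Omega_p\to\Omega_{\sigma p}$, and these preserve continuity. Let $M/K$ be a finite Galois extension with group $G$. By lemma 4.2.1 (b), two continuous families of $K$-embeddings $M\to\Omega_p$ on a connected set differ by a unique element of $G$.

\St{Proposition 4.3.2}{{\rm(a)} Suppose that every point of $W_2$ is the center of a ball $D$ such that $M$ has a continuous family of embeddings on $D\cap W_1$. Then $M$ has such a family on $W_1$.

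{\rm(b)} If $(z_p)$ is such a family on $W_1$, there is a homomorphism $\rho:S\to G$ with $\sigma\circ z_p=z_{\sigma p}\circ\rho(\sigma)$ for all $\sigma$ and $p$.}

\Pf (a) By (4.3.1), the families attached to $D$ and $D'$ differ on $D\cap D'\cap W_1$ by a constant $g_{DD'}\in G$. These constants form a cocycle on the union $W$ of the balls. The open set $W$ is connected, and it contains $W_2$. Every loop in $W$ is homotopic to a polygon with sufficiently general vertices. The cone over this polygon from a sufficiently general point misses a given countable family of subspaces of codimension $3$, so it lies in $W_2$. Thus $W$ is simply connected, the cocycle is a coboundary, and the families can be glued.

(b) Compare the families $(z_p)$ and $(\sigma\circ z_{\sigma^{-1}p})$ on the connected set $W_1$.

\smallskip
\n{\it Remark} 4.3.3. Let $M$ be the splitting field of an \'etale $K$-algebra $E'$, and let $W$ be connected. If $E'\otimes\OO(W)$ is split, $M$ has a continuous family of embeddings on $W$. Indeed, the scheme of splittings of $E'$ is a disjoint union of copies of ${\rm Spec}\,M$, and $\OO(W)$ has no nontrivial idempotent.

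\Sec{\S5. Proof of theorem 2.2.1}

\Sub{5.1. The form $q$.}

Let $k$ be formally real; we may assume $m\geqslant1$. Take $k_1=k(x_1,\dots,x_m)$, and let $S=S_m$ act on $\Omega=k_1(a_1,\dots,a_m)$ by permuting the $x_i$ and the $a_i$ simultaneously. The field $K=\Omega^S$ is purely transcendental over $k$: it is generated by the elementary symmetric functions of the $x_i$ and by the $\sum_i a_ix_i^j$, $0\leqslant j<m$. Put $E=K(x_1)$ and $a=a_1\in E$. Over $\Omega$, the forms $q_E$ and $q_{E,a}$ become $m\<1\>$ and $\<a_1,\dots,a_m\>$.

We take for $q$ the trace form of $K(t)^\e\times E(t)[\sqrt{ta}]$ over $K(t)$:
$$q=\e\<1\>+\<2\>q_E+\<2t\>q_{E,a}.$$

\St{Proposition 5.1.1}{Let $E'$ be an \'etale $K$-algebra and let $a'\in E'^\times$, with $q_{E'}\simeq q_E$ and $q_{E',a'}\simeq q_{E,a}$. Let $M$ be the splitting field of $E'$, and $G$ its Galois group.

{\rm(a)} The $m$ images of $a'$ in $M$ are linearly independent in $M^\times/M^{\times2}$.

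{\rm(b)} $G$ contains a conjugate of $S_{2h}$, where $h=[m/2]$.}

This implies th.~2.2.1. Indeed, $q$ is anisotropic over $K((t))$, since it is positive definite for an ordering of $\Omega((t))$ in which $t$ and the $a_i$ are positive. If $q_L\simeq q$, then (1.3.3), Springer's theorem and Witt cancellation show that, over $K((t))$, we have $L\simeq K((t))^\e\times E'((t))[\sqrt{ta'}]$, with $(E',a')$ as in the proposition. Adjoining $\sqrt t$, we see that the Galois group of $L$ contains that of $E'[\sqrt{a'}]$ over $K$. By (a) the latter is $\{\pm1\}^m\rtimes G$, and by (b) it contains a conjugate of $H_n$.

\smallskip
In the rest of \S5 we fix $E',a',M,G$ and prove prop.~5.1.1.

\Sub{5.2. The local structure of $(E',a')$.}

Let $p\ne0$. Partition $\{1,\dots,m\}$ according to the class of $v_p(a_i)$ in $\Delta_p/2\Delta_p$; we call the parts the {\it classes at $p$}. In each class $I$ choose one of the variables, and call it $a_I$. For each other $i\in I$, the quotient $a_i/a_I$ is the product of a square and of a monomial $s_i=a^{\la_i}$ with $\la_i\in\Lambda_p$. Put $s_i=1$ if $a_i=a_I$. The $\la_i$ are linearly independent mod $2$, so
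$$\textstyle\sum_I(|I|-1)\leqslant{\rm rank}\,\Lambda_p.\leqno(5.2.1)$$

\St{Lemma 5.2.2}{There are \'etale $\kappa_p$-algebras $E_I$ of rank $|I|$, elements $u_I\in E_I^\times$, a ball $D$ centered at $p$, and an isomorphism
$$E'\otimes_K\OO(D)\simeq\textstyle\prod_I E_I\otimes_{\kappa_p}\OO(D)$$
which sends $a'$ to $(a_Iu_I)_I$ times the square of a unit. Over $\kappa_p$ we have
$$\textstyle\sum_I q_{E_I}\simeq m\<1\>\quad\hbox{and}\quad q_{E_I,u_I}\simeq\sum_{i\in I}\<s_i\>.$$}

\Pf The field $\kappa_p$ has an ordering in which all the monomials $a^\la$ are positive. So the forms $m\<1\>$ and $\sum_{i\in I}\<s_i\>$ are anisotropic over $\kappa_p$. Apply lemma 1.3.2 to $E'\otimes\Omega_p$, whose trace form is $m\<1\>$. By Springer's theorem $q_\mu=0$ for $\mu\ne0$. Hence $E'\otimes\Omega_p=E_0\otimes\Omega_p$, where $E_0$ is an \'etale $\kappa_p$-algebra with $q_{E_0}\simeq m\<1\>$.

On each field factor, $a'$ is the product of a monomial, of an element of $E_0$, and of a square. Group the factors according to the class of this monomial in $\Delta_p/2\Delta_p$, and compare $q_{E',a'}$ with $\sum_I\<a_I\>\sum_{i\in I}\<s_i\>$ by Springer's theorem. This gives the $E_I$, the $u_I$ and the isomorphism over $\Omega_p$. The isomorphism extends to a ball by \S4.2.

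\smallskip
If $p\in W_1$, the classes are singletons, except possibly for one pair. Since $E_0$ has discriminant $1$, all the $E_I$ are split. Therefore:

\smallskip
\n(5.2.3) \ {\it For $p\in W_1$, the set $\Sigma_p=\Hom_K(E',\Omega_p)$ has $m$ elements. Modulo $2\Delta_p$, the $v_p(\xi(a'))$ with $\xi\in\Sigma_p$ are, up to order, the $v_p(a_i)$.}
\smallskip

Taking $p\in W_0$, we obtain prop.~5.1.1 (a). Part (b) is empty for $m=1$. For $m=2,3$ it holds because the discriminant of $E'$ is not a square, so that $G$ contains a transposition. {\it From now on, $m\geqslant4$.}

\Sub{5.3. A lemma on functions of two variables.}

Let $\Lambda\subset\Z^m$ be a subgroup of rank $2$, and let $y_1,y_2$ be the monomials corresponding to a basis of $\Lambda$. We write $(d,d')$ for the Brauer class of a quaternion algebra.

\St{Lemma 5.3.1}{Let $d\in k_1(y_1,y_2)^\times$ satisfy $(d,-1)=(d,y_1)=(d,y_2)=0$ over $k_1(y_1,y_2)$. Then $d$ is a square in $\OO(W_1)$.}

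\Pf Let $R=k_1[y_1^{\pm1},y_2^{\pm1}]$ and $R'=R[i,\sqrt{y_1},\sqrt{y_2}]$, where $i^2=-1$. Both rings are factorial, and $R'/R$ is Galois \'etale of degree $8$. We may assume that $d$ is a square-free element of $R$. Let $\pi$ be a prime factor of $d$. Taking residues at $\pi$, we see that $-1,y_1,y_2$ are squares in its residue field. So $\pi$ splits completely in $R'$, and it is a norm up to a unit. Hence
$$d=d_0\,N_{R'/R}(f),\qquad f\in R',\quad d_0=c_0\,y_1^{\alpha_1}y_2^{\alpha_2},\quad c_0\in k_1^\times.$$
The element $d_0$ satisfies the same three conditions as $d$. Since $-1$ is not a square in $k_1$, the residues of $(d_0,-1)$ at $y_1=0$ and $y_2=0$ show that $\alpha_1,\alpha_2$ are even. The residue of $(c_0,y_1)$ then shows that $c_0$ is a square. We may thus assume that $d=g\bar g$, where $g=N_{R'/R[i]}(f)$ and the bar is conjugation $i\mapsto-i$.

Let $p\in W_1$. We claim that $g$ is a square in the field $\Omega_p(i)$. The exponents of $f$ lie in $\frac12\Lambda$, on which $p$ is a nonzero linear form. Let $f_0$ be the sum of the terms of $f$ of smallest weight. The group ${\rm Gal}(R'/R[i])=\Hom(\frac12\Lambda,\pm1)$ contains an element $\iota\ne1$ which is trivial on the kernel of $p$, and then $\iota f_0=\pm f_0$. Let $\gamma$ be an element of this group other than $1$ and $\iota$. The product $g_0=f_0\cdot\gamma f_0$ is fixed by $\iota$ and by $\gamma$, so it lies in $R[i]$. The part of smallest weight of $g$ is $g_0\cdot\iota g_0=g_0^2$. The claim now follows from Hensel's lemma.

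Write $g=(\alpha+i\alpha')^2$ with $\alpha,\alpha'\in\Omega_p$, and put $z_p=\alpha^2+\alpha'^2$. Then $z_p^2=d$. Because $\Omega_p(i)$ is a field, $(\alpha,\alpha')$ is unique up to sign, so {\it $z_p$ does not depend on any choice}. By lemma 4.2.1 (a), the pair $(\alpha,\alpha')$ can be chosen continuously near each point. Hence $(z_p)$ is continuous.

\Sub{5.4. The monodromy is generated by $3$-cycles.}

Let $N$ be the normal subgroup of $G$ generated by the $3$-cycles belonging to $G$.

\St{Proposition 5.4.1}{There is a continuous family of $K$-embeddings $z_p:M^N\to\Omega_p$, $p\in W_1$.}

\Pf We check the hypothesis of prop.~4.3.2 (a) at a point $p\in W_2$. By (5.2.1) there are two cases.

(i) {\it The classes at $p$ are singletons, except possibly for one with $2$ or $3$ elements.} The Galois group of $E'\otimes\Omega_p$ consists of even permutations and moves at most three points, so it lies in $N$. Thus $M^N$ embeds in $\Omega_p$, and lemma 4.2.1 (a) applies.

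(ii) {\it Two classes $I,I'$ are pairs, and the others are singletons.} Then $\Lambda_p$ has rank $2$. Since $\sum q_{E_I}$ has determinant $1$, we have $E_I\simeq E_{I'}\simeq\kappa_p[\sqrt d]$ for some $d$. Lemma 5.2.2 and Witt cancellation give $\<2,2d,2,2d\>\simeq4\<1\>$, that is, $\<d,d\>\simeq\<1,1\>$. So $(d,-1)=0$.

We also have $q_{E_I,u_I}\simeq\<1,s\>$ and $q_{E_{I'},u_{I'}}\simeq\<1,s'\>$, where the exponents of the monomials $s,s'$ form a basis of $\Lambda_p/2\Lambda_p$. Comparing determinants, we find that $-s$ is, up to a square, the norm of $u_I\sqrt d$. So $(d,-s)=0$, and hence $(d,s)=0$. In the same way $(d,s')=0$. Lemma 5.3.1 therefore applies to $\Lambda_p$ and $d$. By lemma 5.2.2, $E'\otimes\OO(D\cap W_1)$ is split, and we conclude by remark 4.3.3.

\Sub{5.5. End of the proof of proposition 5.1.1.}

Let $\Sigma=\Hom_K(E',M)$. The subgroup of $G$ generated by its transpositions is the product of the symmetric groups on its orbits in $\Sigma$. Call {\it blocks} the orbits with at least two elements; they are permuted by $G$. We must find a block with at least $2h$ elements. Note the following facts.

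\smallskip
(1) {\it The images in $G/N$ of the transpositions of $G$ commute.} Indeed, the commutator of two transpositions is trivial or is a $3$-cycle.

(2) {\it $N$ preserves each block, and acts on it by even permutations.} Indeed, a $3$-cycle cannot send a block to another one, since it would move at least four points. Its support is thus inside the block or disjoint from it.

(3) {\it Two transpositions of $G$ with the same image in $G/N$ are supported in the same block.} This follows from (2).
\smallskip

Let $(z_p)$ be as in prop.~5.4.1, and let $\rho:S_m\to G/N$ be the homomorphism of prop.~4.3.2 (b). For $p\in W_1$, an extension $\tilde z_p:M\to\Omega_p$ of $z_p$ identifies $\Sigma$ with $\Sigma_p$.

Let $\sigma=(i\ j)$, and let $p\in W_1$ satisfy $p_i=p_j$. Then $\sigma$ acts on $\Omega_p$ and preserves $v_p$. By (5.2.3), it fixes all the elements of $\Sigma_p$ except possibly the two for which $v_p(\xi(a'))\equiv v_p(a_i)$ mod $2\Delta_p$. It does exchange these two, since it changes the sign of $\prod_{l<l'}(x_l-x_{l'})$, which is a square root of the discriminant of $E'$. So $\rho(\sigma)$ is the image of the corresponding transposition of $\Sigma$, and this transposition belongs to $G$.

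By (1), $\rho(S_m)$ is abelian. Hence $\rho$ takes the same value on all the transpositions of $S_m$. By (3), all the transpositions of $\Sigma$ just found are supported in a single block $\beta$. By (2), the subset $\beta_p=\tilde z_p(\beta)$ of $\Sigma_p$ does not depend on the choice of $\tilde z_p$. We have shown:

\smallskip
\n(5.5.1) \ {\it If $p\in W_1$ and $p_i=p_j$, then $\beta_p$ contains the two $\xi\in\Sigma_p$ such that $v_p(\xi(a'))\equiv v_p(a_i)$ {\rm mod} $2\Delta_p$.}
\smallskip

Now choose a point $p^*$ for which $\Lambda^*=\Lambda_{p^*}$ is generated by the exponents of $a_1/a_2,\dots,a_{2h-1}/a_{2h}$. Its classes are the pairs $I_j=\{2j-1,2j\}$ with $j\leqslant h$, and $\{m\}$ if $m$ is odd. Apply lemma 5.2.2 at $p^*$. For $p\in D\cap W_1$, it partitions $\Sigma_p$ into subsets $\Sigma_p^I=\Hom(E_I,\Omega_p)$, with $|\Sigma^I_p|=|I|$. By lemma 4.2.1, the $\tilde z_p$ can be chosen continuously near each point, so $|\beta_p\cap\Sigma_p^I|$ is locally constant. By (4.3.1) it is constant on $D\cap W_1$.

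We compute it for $I=I_j$ at a point $p\in D\cap W_1$ with $p_{2j-1}=p_{2j}$. Here $\Lambda_p\subset\Lambda^*$. If $J$ is a class at $p^*$ and $\xi\in\Sigma_p^J$, then $\xi(a')$ is $a_J\,\xi(u_J)$ times a square. Since $\xi(u_J)$ is algebraic over $\kappa_{p^*}$, a nonzero multiple of its valuation lies in $\Lambda^*/\Lambda_p$. As $\Z^m/\Lambda^*$ is torsion-free, its valuation itself lies there. So $v_p(\xi(a'))$ and $v_p(a_J)$ have the same image in $\Z^m/(\Lambda^*+2\Z^m)$, and this image determines $J$. The two elements of (5.5.1) therefore form the set $\Sigma_p^{I_j}$.

Thus $|\beta_p\cap\Sigma_p^{I_j}|=2$ on $D\cap W_1$, for $j=1,\dots,h$. Hence $|\beta|\geqslant2h$. This proves prop.~5.1.1, and with it th.~2.2.1.

\Sec{\S6. Proof of theorem 2.2.3}

\Sub{6.1. The form $q$.}

We may assume $h\geqslant2$. We use \S4 with $k_1=k(x_1,\dots,x_h)$, with the $2h$ variables $a_1,\dots,a_h,b_1,\dots,b_h$, and with $S=S_h$ permuting the indices. As in \S5.1, $K=\Omega^S$ is purely transcendental over $k$. Put $E=K(x_1)$, $a=a_1$, $b=b_1$. Let $q$ be the trace form of the algebra $L$ over $K(t_1,t_2,t_3)$ which is the product of
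$$E(t_1,t_2,t_3)[\sqrt{t_1a},\sqrt{t_2b}],$$
of $\e$ factors of rank $1$, and, if $c\geqslant2$, of $K(t_1,t_2,t_3)[\sqrt{t_3}]$. For $c\leqslant1$ its Galois group lies in $A_n$. Let $L'$ be an \'etale algebra with $q_{L'}\simeq q$.

\St{Lemma 6.1.1}{Let $F^*\supset\Omega(t_1,t_2,t_3)$ be a field as in {\rm\S1.3}, with algebraically closed residue field. Suppose that the values of the $a_i,b_i,t_j$ are linearly independent in $V$. Then $L'\otimes F^*\simeq L\otimes F^*$.}

\Pf The group of square classes of $F^*$ is $V$, and its Witt ring is $\F_2[V]$. For each field factor $M$ of $L'\otimes F^*$, let $U_M\subset V$ be the group of classes which become squares in $M$. Its order divides $[M:F^*]$. By (1.3.1), the Witt class of $q_M$ is the sum of the elements of $U_M$. The nontrivial classes occurring in $q$ are
$$t_1a_i,\quad t_2b_i,\quad t_1t_2a_ib_i\quad(1\leqslant i\leqslant h),\qquad\hbox{and } t_3\hbox{ if }c\geqslant2.\leqno(*)$$
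They span a space of dimension $[n/2]$, so $\sum\dim U_M\geqslant[n/2]$. On the other hand $2\dim U_M\leqslant[M:F^*]$, and these degrees add up to $n$. It follows that $\sum\dim U_M=[n/2]$, that the sum of the $U_M$ is direct, and that $[M:F^*]-2\dim U_M\leqslant1$. The last inequality forces $\dim U_M\leqslant2$ and $M=F^*(\sqrt{U_M})$.

Since the sum is direct, there is no cancellation in $\F_2[V]$ among nontrivial classes. So the nontrivial elements of the $U_M$ are exactly the classes $(*)$. The only triples in $(*)$ with product $1$ are the $\{t_1a_i,t_2b_i,t_1t_2a_ib_i\}$. By directness again, each such triple lies in a single $U_M$. The lemma follows.

\Sub{6.2. End of the proof.}

Let $p\in W_1$. If $\Lambda_p=\Z\la\ne0$, compose $v_p$ with the $a^\la$-adic valuation of $\kappa_p$; otherwise keep $v_p$. This gives a valuation of $\Omega_p$ for which the values of the $2h$ variables form a basis of the value group. Let $\Omega^*$ be the strict henselization of $\Omega_p$ for it. Lemma 6.1.1 applies to $F^*=\Omega^*((t_1))((t_2))((t_3))$.

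The $t$-adic valuation has the same value group $\Z^3$ on $F^*$ as on $F=K((t_1))((t_2))((t_3))$. So $L'\otimes F$ has ramification of exponent $2$, as $L$ does. In lemma 1.3.2, its factor corresponding to the plane $U$ spanned by $t_1,t_2$ is $(E'\otimes F)[\sqrt{t_1a'},\sqrt{t_2b'}]$, where $(E',a',b')$ is defined over $K$ and does not depend on $p$. By the uniqueness in that lemma, $E'$ has rank $h$, and it has $h$ homomorphisms $\xi_{1,p},\dots,\xi_{h,p}$ into $\Omega^*$ which satisfy
$$v_p(\xi_{i,p}(a'))\equiv v_p(a_i),\qquad v_p(\xi_{i,p}(b'))\equiv v_p(b_i)\pmod{2\Delta_p}.\leqno(6.2.1)$$
Since $\Lambda_p$ has rank $\leqslant1$, the $h$ pairs $(v_p(a_i),v_p(b_i))$ are distinct mod $2\Delta_p$. So (6.2.1) characterizes $\xi_{i,p}$. Conjugation over $\Omega_p$ preserves $v_p$; hence $\xi_{i,p}$ takes its values in $\Omega_p$.

The family $(\xi_{i,p})_p$ is continuous. To see this, write $\xi_{i,p}(a')=a_isz^2$ and $\xi_{i,p}(b')=b_is'z'^2$, with $s,s'\in\kappa_p^\times$. By lemma 4.2.1, $\xi_{i,p}$, $z$ and $z'$ extend continuously to a ball $D$. At a point $p'\in D\cap W_0$, the extension of $\xi_{i,p}$ satisfies (6.2.1) modulo $\Lambda_p+2\Z^{2h}$, so it is $\xi_{i,p'}$. The same holds near every point of $D\cap W_1$. As $W_0$ is dense, lemma 4.2.1 (b) shows that the extension is $\xi_{i,p'}$ at every $p'\in D\cap W_1$.

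By remark 4.3.3 and prop.~4.3.2 (b), we get a homomorphism $\rho$ from $S_h$ to the Galois group of $E'$. By (6.2.1) we have $\sigma\circ\xi_{i,p}=\xi_{\sigma i,\sigma p}$, so $\rho$ is injective. The Galois group of $E'$ is therefore $S_h$. It is a quotient of that of $L'\otimes F$, which proves th.~2.2.3.

\Sec{\S7. Proof of theorem 2.3.1}

\Sub{7.1. Four forms over $\Q$.}

As in Florence's examples [Fl 04], we use the fact that the power classes of a local field become more numerous in a finite extension. Put
$$\phi_1=\<1,3\>,\quad\phi_2=\<1,5\>,\quad\phi_3=\<1,6\>,\quad\phi_4=\<7,7,7\>.$$

\St{Lemma 7.1.1}{These forms have no common nonzero value over $\Q$. They have one over $k'=\Q(\sqrt[3]2)$.}

\Pf A common value $x$ of $\phi_1,\phi_2,\phi_3$ has trivial $2$-adic Hilbert symbol with $-3,-5,-6$. These three numbers generate $\Q_2^\times/\Q_2^{\times2}$, so $x$ is a square in $\Q_2$. Over $\Q_2$ we have $\phi_4\simeq\<-1,-1,-1\>$, and this form does not represent $1$.

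The field $k'$ has a single place above $2$, and its completion $k'_2$ has $32$ square classes. Let $k''=k'(\sqrt{-3},\sqrt{-5},\sqrt{-6})$. The local norms from $k''$ have index $8$ in $k_2'^\times$. By density, some $x\in N_{k''/k'}(k''^\times)$ is not a square in $k'_2$. This $x$ is represented by $\phi_1,\phi_2,\phi_3$, and it is positive at the real place. The form $\<7,7,7,-x\>$ is isotropic at the infinite places and at the odd places. It is isotropic over $k'_2$ because its determinant is not a square there. By the Hasse--Minkowski theorem, $\phi_4$ represents $x$.

\Sub{7.2. The case $n=18$.}

Over $K=\Q(t_1,t_2,t_3)$, consider the form of rank $18$
$$q=\<2\>\Big(6\<1\>+\<t_1,t_2,t_1t_2\>+\<t_3\>\phi_1+\<t_1t_3\>\phi_2+\<t_2t_3\>\phi_3+\<t_1t_2t_3\>\phi_4\Big).$$
In $V=\F_2^3$, let $P$ be the plane spanned by the exponents of $t_1,t_2$. Let $\mu_1,\dots,\mu_4$ be the other four points, so that the coefficient of $\phi_j$ above is $t^{\mu_j}$.

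Over $k'$, write each $\phi_j$ as $\<x\>+\sum_l\<y_{jl}\>$, with $x$ a common value. There are five elements $y_{jl}$. By (1.1.1), $q$ is the trace form over $k'K$ of the product of $k'K[\sqrt{t_1},\sqrt{t_2},\sqrt{xt_3}]$ and of the five algebras $k'K[\sqrt{y_{jl}t^{\mu_j}}]$.

Suppose now that $q=q_L$ over $F=\Q((t_1))((t_2))((t_3))$. The form $q$ is anisotropic, so lemma 1.3.2 applies. By Springer's theorem,
$$q_0\simeq6\<2\>,\qquad q_\nu\simeq\<2\>\ \ (\nu\in P,\ \nu\neq0),\qquad q_{\mu_j}\simeq\<2\>\phi_j.$$
Let $n_U$ be the rank of $E_U$, and say that $U$ {\it occurs} if $n_U\ne0$. We have $\sum n_U=6$ and $\sum n_U|U|=18$, whence
$$\textstyle\sum_U n_U(|U|-2)=6.\leqno(7.2.1)$$
Each $\nu\in P-\{0\}$ lies in exactly one $U$ which occurs, and this $U$ has $n_U=1$.

If $V$ occurs, then $\beta_V$ is trivial on $P$. So $\beta_V(\mu_j)$ does not depend on $j$, and it is a common value of the $\phi_j$. This contradicts lemma 7.1.1.

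Suppose that $V$ does not occur. Every plane meets $P-\{0\}$. By (7.2.1), exactly three planes occur, one through each $\nu\in P-\{0\}$, and $U=0$ does not occur. The other $U$ which occur are lines $\{0,\mu_j\}$, and their $n_U$ add up to $3$. Computing $\det q_0$ gives:

\smallskip
\n(7.2.2) \ {\it The product of the discriminants of the $E_U$, for $U$ a line, is $2$ mod squares.}
\smallskip

Each of the three planes is of the form $U=\{0,\nu,\mu_i,\mu_j\}$, with $\beta_U(\mu_i)\beta_U(\mu_j)=\beta_U(\nu)=2$. View it as an edge joining $\mu_i$ to $\mu_j$. Two disjoint edges would have the same $\nu$, so the three edges form a star or a triangle. The ranks of the $q_{\mu_j}$ are $2,2,2,3$. This leaves three possibilities.

\smallskip
(i) {\it A star, necessarily centered at $\mu_4$.} The lines through $\mu_1,\mu_2,\mu_3$ have $n_U=1$. This contradicts (7.2.2).

(ii) {\it The triangle $\mu_1\mu_2\mu_3$.} Then $\det\phi_1\det\phi_2\det\phi_3=2^3$ mod squares. But this product is $90$.

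(iii) {\it A triangle which omits some $\mu_j$ with $j\leqslant3$.} The line $U$ through $\mu_j$ has $n_U=2$, and the line through $\mu_4$ has rank $1$. By (7.2.2), $E_U=\Q(\sqrt2)$, and $\phi_j\simeq q_{E_U,u}$ for some $u$. So $\det\phi_j=2N(u)$ is a norm from $\Q(\sqrt2)$. This is false for $3$, $5$ and $6$, since the primes $3$ and $5$ are inert.
\smallskip

Thus $q$ is not a trace form over $F$, nor over $K$.

\Sub{7.3. The case $n>18$.}

Let $q$ be an example of even rank over a field $K$, positive definite for some ordering. Then $q+\<2,2t\>$ is such an example over $K(t)$. Indeed, it becomes a trace form when $q$ does, and it is anisotropic over $K((t))$. If it were a trace form there, the algebra $E$ of (1.3.3) would have rank $1$, and Witt cancellation would give $q\simeq q_{L_0}$. This settles all even $n\geqslant18$.

Finally, let $q$ have even rank. By th.~2.1.1 and Witt cancellation, $q+\<1\>$ is a trace form if and only if $q$ is one. This settles odd $n$, and completes the proof of th.~2.3.1.

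\bigskip
\centerline{\bf References}
\medskip

\n[Be 90] V.G. Berkovich, {\it Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. {\bf33}, A.M.S., 1990.

\n[CP 84] P.E. Conner \& R. Perlis, {\it A survey of trace forms of algebraic number fields}, World Scientific, 1984.

\n[EK 94] M. Epkenhans \& M. Kr\"uskemper, {\it On trace forms of \'etale algebras and field extensions}, Math. Z. {\bf217} (1994), 421--434.

\n[EP 05] A.J. Engler \& A. Prestel, {\it Valued fields}, Springer-Verlag, 2005.

\n[Fl 04] M. Florence, {\it Z\'ero-cycles de degr\'e un sur les espaces homog\`enes}, Int. Math. Res. Not. (2004), no.~54, 2897--2914.

\n[KKS 78] D. Kazhdan, B. Kostant \& S. Sternberg, {\it Hamiltonian group actions and dynamical systems of Calogero type}, Comm. Pure Appl. Math. {\bf31} (1978), 481--507.

\n[La 05] T.Y. Lam, {\it Introduction to quadratic forms over fields}, A.M.S. GSM {\bf67}, 2005.

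\n[Me 90] J-F. Mestre, {\it Extensions r\'eguli\`eres de $\Q(T)$ de groupe de Galois $\tilde A_n$}, J. Algebra {\bf131} (1990), 483--495.

\n[Ro 99] M. Rost, {\it A descent property for Pfister forms}, J. Ramanujan Math. Soc. {\bf14} (1999), 55--63.

\n[RS 19] Z. Reichstein \& A.K. Shukla, {\it Essential dimension of double covers of symmetric and alternating groups}, arXiv 1906.03698.

\n[Se 03] J-P. Serre, {\it Cohomological invariants, Witt invariants, and trace forms}, notes by S. Garibaldi, ULS {\bf28}, A.M.S., 2003, 1--100.

\n[Se 24] J-P. Serre, {\it Invariants cohomologiques mod $2$ et invariants de Witt des groupes altern\'es}, arXiv preprint, January 2024.

\n[STZ 26] F. Scavia, Y. Tschinkel \& Z. Zhang, {\it Noether's problem for alternating groups}, arXiv 2612.15264.

\n[Wi 98] G. Wilson, {\it Collisions of Calogero--Moser particles and an adelic Grassmannian}, Invent. math. {\bf133} (1998), 1--41.

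\end{document}
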